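\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{Markov type does not characterize smoothness of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} For each $r\in(1,2)$ we construct a separable
Banach space which has Markov type $2$, and for which the supremum of
the power types of smoothness of equivalent norms is $r$. Hence the
converse to the theorem of Naor, Peres, Schramm and Sheffield (2006),
that $p$-smooth spaces have Markov type $p$, fails for every
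$p\in(1,2]$. In our spaces the martingales generated by reversible
Markov chains grow no faster than in Hilbert space, while other
martingales grow much faster.
\medskip

\noindent{\bf Keywords:} Banach space, Markov type, martingale,
reversible Markov chain, Ribe program, summing norm, uniform smoothness
\medskip

\noindent{\bf 2020 Mathematics Subject Classification.} Primary: 46B85;
Secondary: 46B03, 46B07, 46B09, 60G42, 60J10.

\tableofcontents

\section{Introduction and the problem}

The Ribe program seeks metric descriptions of local properties of
Banach spaces, see \cite{Nao12}. For the existence of an equivalent norm
with modulus of convexity of a given power type, such a description is
provided by Markov convexity \cite{LNP09,MN13}. For smoothness, the
classical candidate is the following invariant of Ball \cite{Bal92}.

\begin{definition}
A metric space $(X,d)$ has \emph{Markov type $p$} if there is $C<\infty$
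such that
\[
\E\, d(f(Z_n),f(Z_0))^p\le C\,n\,\E\, d(f(Z_1),f(Z_0))^p
\]
for every stationary reversible Markov chain $\{Z_s\}_{s\ge0}$ on a
finite set $\Omega$, every $f:\Omega\to X$ and every $n\in\mathbb N$.

A Banach space is \emph{$p$-smoothable}, $1<p\le2$, if it has an
equivalent norm whose modulus of smoothness is $O(\tau^p)$.
\end{definition}

Naor, Peres, Schramm and Sheffield \cite{NPSS06} proved that
$p$-smoothable spaces have Markov type $p$. This leads to the following
question.

\begin{problem}\label{P:main}
Let $1<p\le 2$. Is every Banach space with Markov type $p$
$p$-smoothable?
\end{problem}

The qualitative form of the problem, a question of Naor, was recently
answered in the affirmative in \cite{OAI26}: a Banach space with Markov
type $p>1$ is superreflexive. By \cite{Pis75a} such a space is
$p'$-smoothable for some $p'>1$. This is the strongest earlier result
known to us. We show that one cannot take $p'=p$. In fact, no value
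$p'>1$ works for all spaces with Markov type $2$.

\begin{theorem}\label{T:main}
For each $r\in(1,2)$ there is a separable real Banach space $X_r$ with
the following properties.
\begin{itemize}
\item[{\bf (a)}] $X_r$ has Markov type $q$ for every $q\in(1,2]$.
\item[{\bf (b)}] $X_r$ is not $p$-smoothable for any $p>r$.
\item[{\bf (c)}] $X_r$ is $p$-smoothable for every $p\in(1,r)$.
\end{itemize}
In particular, the answer to Problem \ref{P:main} is negative for every
$p\in(1,2]$.
\end{theorem}

Ball \cite{Bal92} proved that Lipschitz maps from subsets of a space with
Markov type $2$ into a Hilbert space extend to the whole space, the
Lipschitz constant being multiplied by a bounded factor. So this
nonlinear form of Maurey's extension property does not force any fixed
power type of smoothness either.

\begin{corollary}
For each $p\in(1,2]$ there are a superreflexive space $X$ which is not
$p$-smoothable and $C<\infty$ such that every $L$-Lipschitz map from a
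subset of $X$ into a Hilbert space has a $CL$-Lipschitz extension to $X$.
\end{corollary}

Our plan resembles Ostrovskii's proof that metric spaces with thick
families of geodesics are not test spaces for the Radon-Nikod\'ym
property \cite[Section 4.4]{Ost13}. He observed that a given metric
structure produces only martingales of a restricted kind, in his case
martingales with a bound on the number of atoms at each step. He then
used a space of Bourgain and Rosenthal \cite{BR80} in which these
martingales behave well and others do not.

Here we consider smoothness. The martingales produced by Markov
type are the following ones.

\begin{definition}\label{D:driven}
Let $\{Z_s\}$ be a stationary reversible Markov chain on a finite set
$\Omega$ with transition matrix $P$. Let $\omega:\Omega\times\Omega\to X$
satisfy $\sum_bP(a,b)\omega(a,b)=0$ for all $a\in\Omega$. We say that the
martingale
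\[
M_n=\sum_{s=0}^{n-1}\omega(Z_s,Z_{s+1})
\]
is \emph{driven by a reversible chain}.
\end{definition}

\begin{theorem}\label{T:driven}
There is $C=C(r)$ such that each $X_r$-valued martingale driven by a
reversible chain satisfies
$\E\|M_n\|^2\le C\,n\,\E\|\omega(Z_0,Z_1)\|^2$ for all $n$.
\end{theorem}

The bound on the number of atoms is replaced here by Lemma
\ref{L:descent}. Roughly, it says that a reversible chain which makes
$\ell$ successive unpredictable moves down a tree has to visit about
$\ell^2$ vertices on average. A general martingale needs only $\ell$.
The norm of $X_r$ is designed to detect this difference.

\begin{remark}
The norm is assembled from summing functionals along the branches of a
tree. It is a relative of the summing norm used in
\cite[Section 5]{Ost13}, of the James tree space \cite{Jam74}, and of the
spaces of Pisier and Xu \cite{PX87}. For examples separating Rademacher
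type from smoothness see \cite{Pis75b,PX87}. Lemma \ref{L:decomp} uses a
stopping argument of the kind found in \cite{Bur73}. Lemma \ref{L:two} is
a form of the weak type capacitary inequality; a related comparison of
one-sided and two-sided events appears in \cite{Per96}. The passage from
martingales to Markov type is the decomposition of Lyons and Zheng
\cite{LZ88}, used as in \cite{NPSS06}.
\end{remark}

\begin{remark}
The Markov type $2$ constant of $X_r$ must tend to infinity as $r\to1$.
Otherwise an $\ell_2$-sum of such spaces would contradict \cite{OAI26}.
We do not decide whether $X_r$ is $r$-smoothable. Theorem \ref{T:main}
does not exclude other metric descriptions of smoothness; we know the
preprint \cite{EN26} on this subject only by its title.
\end{remark}

We use two results of Pisier \cite[Section 3]{Pis75a}. Throughout the
paper martingales start at $M_0=0$, and $d_s=M_s-M_{s-1}$.

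\begin{theorem}[Pisier]\label{T:Pisier}
{\bf (1)} If $X$ is $p$-smoothable, there is $C$ such that
$\E\|M_n\|^p\le C\sum_{s\le n}\E\|d_s\|^p$ for all $X$-valued martingales.

{\bf (2)} Let $1<\rho\le2$. If there is $C$ such that
$(\E\|M_n\|^2)^{1/2}\le Cn^{1/\rho}\max_{s\le n}\|d_s\|_{L_\infty(X)}$
for all $n$ and all $X$-valued martingales, then $X$ is $p$-smoothable
for each $p\in(1,\rho)$.
\end{theorem}

\section{The spaces $X_r$, proof of Theorem \ref{T:main}(b)}

Fix $r\in(1,2)$ and let $\alpha=2-2/r\in(0,1)$. Let $T$ be the tree of
finite sequences of zeros and ones. We write $|v|$ for the length of $v$,
$v\preceq w$ if $w$ extends $v$, and $v\prec w$ if also $v\ne w$. Let
$c_{00}$ be the space of finitely supported real functions on
$T\setminus\{\emptyset\}$, with unit vectors $e_u$. For $v\prec w$ put
\[
S_{v,w}(x)=\sum_{v\prec u\preceq w}x(u).
\]
For $k\ge0$ let $L_k$ be the set of $v\in T$ whose length is divisible by
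$2^k$. For $v\in L_k$ define the seminorm
\[
[x]_{k,v}=\max\{|S_{v,w}(x)|:\ v\prec w,\ |w|=|v|+2^k\}.
\]
The space $X_r$ is the completion of $c_{00}$ in the norm given by
\[
\|x\|^2=\sum_{k=0}^\infty 2^{-\alpha k}|x|_k^2,
\qquad\hbox{where}\qquad
|x|_k^2=\sum_{v\in L_k}[x]_{k,v}^2 .
\]
For fixed $k$ the seminorms $[\cdot]_{k,v}$ involve disjoint sets of
coordinates. Thus $|e_u|_k=1$ and $\|e_u\|^2=(1-2^{-\alpha})^{-1}$, so the
norm is finite. Writing $\|\cdot\|_2$ for the Euclidean norm, we also have
\begin{equation}\label{E:eucl}
\|x\|_2^2\le 2|x|_0^2\le2\|x\|^2,\qquad |x|_k^2\le 2^k\|x\|_2^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}(b)]
Let $b_1\prec b_2\prec\dots$, with $|b_s|=s$, be a uniformly random branch
of $T$, and let $b_s'$ be the sibling of $b_s$. The vectors
$d_s=e_{b_s}-e_{b_s'}$ are uniformly bounded martingale differences. For
$n=2^k$ we have $S_{\emptyset,b_n}(M_n)=n$, and hence
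$\|M_n\|\ge n^{1-\alpha/2}=n^{1/r}$. By Theorem \ref{T:Pisier}(1), $X_r$
is not $p$-smoothable for $p>r$.
\end{proof}

\section{A decomposition of martingales along branches}\label{S:decomp}

The results of this section apply to general martingales. Let $\{M_s\}$
be a martingale with respect to a filtration $\{\mathcal F_s\}$. We assume
that its differences are uniformly bounded and lie in a fixed
finite-dimensional subspace of $c_{00}$. Let $\zeta$ be an
$\mathcal F_0$-measurable random nonnegative integer with
$\E\zeta^2<\infty$.

Fix an integer $\kappa\ge1$ and put $K=2^\kappa$. By \eqref{E:eucl} and
the orthogonality of martingale differences in $\ell_2$,
\[
\sum_{k<\kappa}\E|M_\zeta|_k^2\le K\,\E\|M_\zeta\|_2^2
\le 2K\,\E\sum_{s=1}^\zeta\|d_s\|^2 .
\]
Therefore
\begin{equation}\label{E:scales}
\E\|M_\zeta\|^2\le 2K\,\E\sum_{s=1}^\zeta\|d_s\|^2
+K^{-\alpha}\sum_{k=0}^\infty2^{-\alpha k}\,\E|M_\zeta|_{k+\kappa}^2 .
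\end{equation}
So our task is to compare the scale $k+\kappa$ with the scale $k$.
\medskip

Fix $k\ge0$ and $o\in L_{k+\kappa}$, and let
\[
V=\{v\in L_k:\ o\preceq v,\ |v|<|o|+K2^k\}.
\]
As $o$ varies, these sets form a partition of $L_k$. We regard $V$ as a
finite tree with root $o$ and $K$ levels. From now on the words
\emph{child} and \emph{parent} refer to this tree, the letters $v,c$ denote
its vertices, and $[\cdot]_v$ means $[\cdot]_{k,v}$.

For an interval $I$ of integers let
$Y_v(I)=\max_{s,t\in I}[M_t-M_s]_v$, and let $Y_v=Y_v([0,\zeta])$. Put
\[
N(\lambda)=\sum_{v}\PP(Y_v>\lambda),\qquad
Q^2=\sum_{s=1}^\zeta\sum_{v}
\left([d_s]_v^2+\E([d_s]_v^2\mid\mathcal F_{s-1})\right).
\]
Since $Y_v\le2\max_{s\le\zeta}[M_s]_v$, Doob's inequality gives
\begin{equation}\label{E:Doob}
\int_0^\infty2\lambda N(\lambda)\,d\lambda=\sum_v\E Y_v^2
\le16\sum_v\E[M_\zeta]_v^2 .
\end{equation}
Also
\begin{equation}\label{E:Q}
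\E Q^2=2\,\E\sum_{s=1}^\zeta\sum_v[d_s]_v^2 .
\end{equation}

In the next lemma $\sigma_c$ should be thought of as the time at which the
vertex $c$ is singled out. After this time the sum along the segment
leading to $c$ is a scalar martingale, which is easy to control.

\begin{lemma}\label{L:decomp}
Let $\mu>0$ and $0<\delta\le1$. Let $\{\sigma_c\}_{c\in V}$ be stopping
times, possibly infinite, such that
\begin{itemize}
\item[{\bf (i)}] $\sigma_c\le\sigma_{c'}$ whenever $c\preceq c'$;
\item[{\bf (ii)}] $[M_s]_c\le\mu$ whenever $s<\sigma_c$ and $s\le\zeta$.
\end{itemize}
Then outside an event of probability at most
\begin{equation}\label{E:except}
\PP(Q>\delta\mu)+\delta^2\sum_c\PP(\sigma_c\le\zeta)
\end{equation}
the following holds. There are vertices $v_0=o,v_1,\dots,v_{K-1}$, each a
child of the preceding one, and times $0\le t_0\le\dots\le t_K=\zeta$ such
that
\begin{equation}\label{E:decomp}
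[M_\zeta]_{k+\kappa,o}\le3K\mu+\sum_{i=0}^{K-1}A_i,
\qquad A_i=[M_{t_{i+1}}-M_{t_i}]_{v_i},
\end{equation}
and for each $i<K$ either $t_i=0$ or $t_i<\sigma_{v_i}$.
\end{lemma}

\begin{proof}
Let $q_s=\sum_v\E([d_s]_v^2\mid\mathcal F_{s-1})$. For $c\ne o$ with parent
$v$ put
\[
\xi_c=\sum_{s\ge1}
{\bf 1}\{\sigma_c<s\le\zeta,\ q_1+\dots+q_s\le\delta^2\mu^2\}\,S_{v,c}(d_s).
\]
The indicators are predictable and $|S_{v,c}(d_s)|\le[d_s]_v$. By
orthogonality $\E\xi_c^2\le\delta^2\mu^2\,\PP(\sigma_c\le\zeta)$. By
Chebyshev's inequality, outside an event of probability at most
\eqref{E:except} we have $Q\le\delta\mu$ and $|\xi_c|\le\mu$ for all $c$.
In this case
\begin{equation}\label{E:after}
|S_{v,c}(M_\zeta-M_{\sigma_c})|\le\mu\quad\hbox{if }\sigma_c\le\zeta,
\qquad [d_s]_v\le\mu\quad\hbox{if }s\le\zeta .
\end{equation}

Choose $w$ attaining the maximum in the definition of
$[M_\zeta]_{k+\kappa,o}$. Let $v_0,\dots,v_{K-1}$ be the vertices of $V$
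preceding $w$, in order, and write $v_K=w$. Then
$S_{o,w}=\sum_{i<K}\varphi_i$, where $\varphi_i=S_{v_i,v_{i+1}}$. Put
\[
t_i=\min\{\zeta,\max\{\sigma_{v_i}-1,0\}\}\quad(i<K),\qquad t_K=\zeta .
\]
These times are nondecreasing by {\bf (i)}, and the last assertion of the
lemma holds. We have
\[
\varphi_i(M_\zeta)=\varphi_i(M_{t_i})+\varphi_i(M_{t_{i+1}}-M_{t_i})
+\varphi_i(M_\zeta-M_{t_{i+1}}).
\]
In absolute value, the first term is at most $\mu$ by {\bf (ii)}, and the
second is at most $A_i$. The third vanishes if $t_{i+1}=\zeta$. Otherwise
$i+1<K$, $\sigma_{v_{i+1}}\le\zeta$ and
$\sigma_{v_{i+1}}-t_{i+1}\in\{0,1\}$, so this term is at most $2\mu$ by
\eqref{E:after}. Summing over $i$ gives \eqref{E:decomp}.
\end{proof}

\section{Martingales driven by reversible chains, proof of Theorem
\ref{T:driven}}

Let $\{Z_s\}$, $\omega$ and $\{M_s\}$ be as in Definition \ref{D:driven}.
Approximating $\omega$ and centering it again, we may assume that its
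values lie in $c_{00}$. Fix $n\ge1$. Let $\zeta$ be independent of the
chain and satisfy
\[
\PP(\zeta\ge s)=\left(\frac n{n+1}\right)^s,\qquad s=0,1,2,\dots .
\]
Then $\E\zeta=n$ and $\PP(\zeta\ge n)\ge1/e$. As $\E\|M_s\|^2$ is
nondecreasing in $s$,
\begin{equation}\label{E:geom}
\E\|M_n\|^2\le e\,\E\|M_\zeta\|^2 .
\end{equation}
We use the notation of Section \ref{S:decomp}, with $\mathcal F_s$
generated by $\zeta,Z_0,\dots,Z_s$.

\subsection{One-sided and two-sided events}

A \emph{path} is a finite nonempty sequence in $\Omega$. For a path
$\gamma$ we denote by $\gamma[s,t]$ its part between the times $s$ and
$t$, and by $\gamma^*$ the path read backwards. Our random path is
$\gamma=(Z_0,\dots,Z_\zeta)$. We write $\PP_a$ for its law when the chain
starts at $a$, and keep $\PP$ for the stationary chain.

An \emph{entrance time} is the first $s\le\zeta$ for which $\gamma[0,s]$
belongs to a prescribed set of paths; it is $\infty$ if there is no such
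$s$. We need two facts.
\begin{itemize}
\item[{\bf (S)}] Let $\sigma$ be an entrance time. Given $\sigma\le\zeta$
and $\gamma[0,\sigma]$, the path $\gamma[\sigma,\zeta]$ has law
$\PP_{Z_\sigma}$.
\item[{\bf (R)}] Under $\PP$ the paths $\gamma$ and $\gamma^*$ have the
same law. In particular, {\bf (S)} applies to $\gamma^*$.
\end{itemize}
The first follows from the strong Markov property and the lack of memory
of $\zeta$. The second is reversibility.

\begin{lemma}\label{L:two}
Let $G$ be a set of paths, and let $B$ be the event that for some
$s\le\zeta$ both $\gamma[s,\zeta]$ and $\gamma[0,s]^*$ belong to $G$. Then
for each entrance time $\sigma$
\[
\PP(\sigma\le\zeta,\ \gamma[\sigma,\zeta]\in G)
\le2\sqrt{\PP(\sigma\le\zeta)\,\PP(B)} .
\]
\end{lemma}

\begin{proof}
For $\theta>0$ let $\Omega_\theta=\{a:\PP_a(G)\ge\theta\}$. Let $E$ be the
event that $Z_s\in\Omega_\theta$ and $\gamma[s,\zeta]\in G$ for some
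$s\le\zeta$. Applying {\bf (S)} at the first visit to $\Omega_\theta$, we
get $\PP(E)\ge\theta\,\PP(\gamma\hbox{ visits }\Omega_\theta)$.

On $E$ let $s$ be the last time with these two properties. Then $\zeta-s$
is an entrance time for $\gamma^*$, and the part of $\gamma^*$ after it is
$\gamma[0,s]^*$. By {\bf (R)} and {\bf (S)}, $\PP(B)\ge\theta\,\PP(E)$.
Thus $\gamma$ visits $\Omega_\theta$ with probability at most
$\theta^{-2}\PP(B)$.

By {\bf (S)}, the probability in the statement equals
\[
\int_0^1\PP(\sigma\le\zeta,\ Z_\sigma\in\Omega_\theta)\,d\theta
\le\int_0^\infty\min\{\PP(\sigma\le\zeta),\theta^{-2}\PP(B)\}\,d\theta .
\]
The last integral is $2\sqrt{\PP(\sigma\le\zeta)\PP(B)}$.
\end{proof}

\subsection{Long descents are rare}

Let $\lambda>0$. In a path $(a_0,\dots,a_j)$, a vertex $v\in V$
\emph{moves on $[s,t]$} if
\[
\Big[\sum_{s\le i<t}\omega(a_i,a_{i+1})\Big]_v>\lambda .
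\]
So $v$ moves on some interval in $\gamma$ exactly when $Y_v>\lambda$. For
$c\in V$ let $F_c^\lambda$ be the set of paths in which some $v\succeq c$
moves on some interval. Each $v$ satisfies $v\succeq c$ for at most $K$
vertices $c$, and so
\begin{equation}\label{E:F}
\sum_c\PP(F_c^\lambda)\le K\,N(\lambda).
\end{equation}
We call $c$ \emph{unexpected} at a state $a$ if
$\PP_a(F_c^\lambda)\le K^{-3}$.

\begin{definition}
A \emph{$\lambda$-descent of length $\ell$} in a path $(a_0,\dots,a_j)$
consists of vertices $v_1\prec\dots\prec v_\ell$ of $V$ and times
$s_1<t_1\le s_2<t_2\le\dots\le s_\ell<t_\ell$ such that
\begin{itemize}
\item $v_i$ moves on $[s_i,t_i]$ for each $i\le\ell$;
\item for each $i<\ell$, the child $c$ of $v_i$ with $c\preceq v_{i+1}$ is
unexpected at $a_{t_i}$.
\end{itemize}
The vertex $v_1$ is called the \emph{head} of the descent.
\end{definition}

A descent in a part of a path is also a descent in the whole path.

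\begin{lemma}\label{L:descent}
Let $\ell\le K$ be a power of $2$. The probability that $\gamma$ contains
a $\lambda$-descent of length $\ell$ is at most $129\,\ell^{-2}N(\lambda)$.
\end{lemma}

\begin{proof}
We write $N=N(\lambda)$ and $F_c=F_c^\lambda$. Let $D_\ell(\gamma)$ be the
largest number of pairwise incomparable vertices which are heads of
descents of length $\ell$ in $\gamma$. We prove by induction that
\begin{equation}\label{E:ind}
\ell^2\,\E D_\ell\le129N .
\end{equation}
Clearly $\E D_1\le N$. Suppose that \eqref{E:ind} holds for some
$\ell\le K/2$.

For $v\in V$ let $G_v$ be the set of paths with the following property:
at some time a child $c$ of $v$ is unexpected, and the part of the path
from that time on contains a descent of length $\ell$ whose head is
$\succeq c$. Let $\rho_v$ be the first time $t$ such that $v$ moves on an
interval ending at $t$. Call $v$ \emph{good} if $\rho_v\le\zeta$ and
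$\gamma[\rho_v,\zeta]\in G_v$.

The first $\ell$ vertices of a descent of length $2\ell$ are good. Indeed,
$\rho_{v_i}\le t_i$, and $v_{i+1},\dots,v_{i+\ell}$ form a descent in
$\gamma[t_i,\zeta]$. Descents with incomparable heads have no common
vertices, so there are at least $\ell D_{2\ell}$ good vertices. Let $B_v$
be the two-sided event associated with $G_v$ in Lemma \ref{L:two}. Since
$\sum_v\PP(\rho_v\le\zeta)=N$, that lemma and the Cauchy--Schwarz
inequality give
\begin{equation}\label{E:good}
\ell\,\E D_{2\ell}\le2\Big(N\sum_v\PP(B_v)\Big)^{1/2}.
\end{equation}

Suppose that $B_v$ occurs, with splitting time $s$. Let $c$ be a child of
$v$ witnessing $\gamma[s,\zeta]\in G_v$, and $c'$ a child witnessing
$\gamma[0,s]^*\in G_v$. We count separately the vertices $v$ for which
$c\ne c'$ and those for which $c=c'$.
\medskip

\noindent{\bf Case 1: $c\ne c'$.} Let $U$ be the subtree of $V$ formed by
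the heads of all descents of length $\ell$ in $\gamma$ or in $\gamma^*$,
together with their ancestors. Then $v$ has two children in $U$. The
number of vertices with at least two children in $U$ does not exceed the
number of leaves of $U$. The leaves are pairwise incomparable heads. So
this case occurs for at most $D_\ell(\gamma)+D_\ell(\gamma^*)$ vertices
$v$. By {\bf (R)}, the expectation of this number is $2\E D_\ell$.
\medskip

\noindent{\bf Case 2: $c=c'$.} There is $t\ge s$ such that $c$ is
unexpected at $Z_t$, and both $\gamma[0,t]^*$ and $\gamma[t,\zeta]$ belong
to $F_c$. Let $\tau_c$ be the first time $t'$ such that $c$ is unexpected
at $Z_{t'}$ and $\gamma[0,t']^*\in F_c$. This is an entrance time. We have
$\tau_c\le t$, and hence $\gamma[\tau_c,\zeta]\in F_c$. For each fixed $c$,
{\bf (S)} and {\bf (R)} give
\[
\PP(\tau_c\le\zeta,\ \gamma[\tau_c,\zeta]\in F_c)
\le K^{-3}\PP(\tau_c\le\zeta)\le K^{-3}\PP(\gamma^*\in F_c)
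=K^{-3}\PP(F_c).
\]
By \eqref{E:F}, the expected number of vertices $v$ in this case is at
most $K^{-2}N$.
\medskip

Thus $\sum_v\PP(B_v)\le2\E D_\ell+K^{-2}N\le259\,\ell^{-2}N$. By
\eqref{E:good},
\[
(2\ell)^2\,\E D_{2\ell}\le8\sqrt{259}\,N\le129N .\qedhere
\]
\end{proof}

\subsection{Comparison of two scales}

The Cauchy--Schwarz inequality gives $|x|_{k+\kappa}^2\le K|x|_k^2$ for all
$x$. For our martingale the factor $K$ can be replaced by a power of
$\log K$, at the price of a term which involves only the differences.

\begin{proposition}\label{P:step}
Let $m=\kappa+1$. For each $k\ge0$,
\[
\E|M_\zeta|_{k+\kappa}^2\le10^4m^3\,\E|M_\zeta|_k^2
+128\,m^2K^8\,n\,\E|d_1|_k^2 .
\]
\end{proposition}\begin{proof}
Fix $o\in L_{k+\kappa}$ and $\Lambda>0$. Put
\[
\mu=\frac{\Lambda}{8mK},\qquad\delta=K^{-3},\qquad
\lambda_j=\frac{\Lambda}{2m2^j}\quad(0\le j\le\kappa).
\]
Note that $\lambda_j\ge\mu$. Let $\sigma_c$ be the first $s\le\zeta$ such
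that
\[
\gamma[0,s]\in F_c^\mu\qquad\hbox{or}\qquad\PP_{Z_s}(F_c^\mu)>K^{-3}.
\]
These entrance times satisfy {\bf (i)} and {\bf (ii)} of Lemma
\ref{L:decomp}. By {\bf (S)}, given $\sigma_c\le\zeta$, the event
$\gamma\in F_c^\mu$ has probability at least $K^{-3}$. Hence
$\sum_c\PP(\sigma_c\le\zeta)\le K^4N(\mu)$ by \eqref{E:F}. So the
exceptional event of Lemma \ref{L:decomp} has probability at most
$\PP(Q>K^{-3}\mu)+K^{-2}N(\mu)$.

Suppose that it does not occur and that $[M_\zeta]_{k+\kappa,o}>\Lambda$.
Since $3K\mu\le\Lambda/2$, inequality \eqref{E:decomp} gives
$\sum_iA_i>\Lambda/2$. Let $A_1^*\ge\dots\ge A_K^*$ be the decreasing
rearrangement of the numbers $A_i$. Then
$\sum_iA_i\le\sum_{j=0}^\kappa2^jA^*_{2^j}$. Therefore, for some $j$, we
can select $2^j$ indices $i$ with $A_i>\lambda_j$.

The selected vertices $v_i$, with the intervals $[t_i,t_{i+1}]$, form a
$\lambda_j$-descent. To see this, let $i$ be a selected index other than
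the last one. Then $i+1<K$ and $t_{i+1}>0$, so
$t_{i+1}<\sigma_{v_{i+1}}$. Consequently
\[
\PP_{Z_{t_{i+1}}}(F^{\lambda_j}_{v_{i+1}})
\le\PP_{Z_{t_{i+1}}}(F^{\mu}_{v_{i+1}})\le K^{-3},
\]
as required. By Lemma \ref{L:descent} we obtain
\[
\PP([M_\zeta]_{k+\kappa,o}>\Lambda)
\le\PP(Q>K^{-3}\mu)+K^{-2}N(\mu)+129\sum_{j=0}^\kappa4^{-j}N(\lambda_j).
\]
This holds for every $\Lambda>0$. Multiplying by $2\Lambda$ and
integrating, we get
\[
\E[M_\zeta]_{k+\kappa,o}^2
\le64m^2K^8\,\E Q^2+(64m^2+516m^3)\sum_v\E Y_v^2 .
\]
By \eqref{E:Q} and stationarity, $\E Q^2=2n\sum_v\E[d_1]_v^2$. It remains
to apply \eqref{E:Doob} and to sum over $o\in L_{k+\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:driven}]
Since $\alpha>0$, we can choose $\kappa$, depending only on $r$, so that
$10^4m^3K^{-\alpha}\le1/2$. By \eqref{E:scales} and Proposition
\ref{P:step},
\[
\E\|M_\zeta\|^2\le(2K+128m^2K^8)\,n\,\E\|d_1\|^2+\tfrac12\E\|M_\zeta\|^2 .
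\]
The left-hand side is finite, because
$\|M_\zeta\|\le\zeta\max\|\omega\|$. So the last term can be absorbed, and
\eqref{E:geom} completes the proof.
\end{proof}

\section{Markov type, proof of Theorem \ref{T:main}(a)}

\begin{proof}
Let $\{Z_s\}$ be a stationary reversible chain on $\Omega$, and let $\nu$
be the law of $(Z_0,Z_1)$. For $g:\Omega\times\Omega\to X_r$ put
\[
\bar g(a)=\sum_bP(a,b)g(a,b),\qquad
U_ng=\sum_{s=0}^{n-1}\big(g(Z_s,Z_{s+1})-\bar g(Z_s)\big).
\]
The linear operator $U_n:L_q(\nu;X_r)\to L_q(\PP;X_r)$ has norm at most
$2n$ for $q=1$. For $q=2$ it has norm at most $2\sqrt{Cn}$, by Theorem
\ref{T:driven}. By the Marcinkiewicz interpolation theorem for
vector-valued functions \cite[Section 2.2]{HNVW16}, for $1<q\le2$ its norm
is at most $C'n^{1/q}$, where $C'$ depends only on $r$ and $q$.

Given $f:\Omega\to X_r$, let $g(a,b)=f(b)-f(a)$. Let $U_n^*g$ be the
variable $U_ng$ computed for the reversed sequence $Z_n,\dots,Z_0$. By
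reversibility it has the same law as $U_ng$. We have
\[
U_ng=f(Z_n)-f(Z_0)-\sum_{s=0}^{n-1}\bar g(Z_s),\qquad
U_n^*g=f(Z_0)-f(Z_n)-\sum_{s=1}^{n}\bar g(Z_s).
\]
Subtracting, we get
\[
2\big(f(Z_n)-f(Z_0)\big)=U_ng-U_n^*g+\bar g(Z_0)-\bar g(Z_n).
\]
Therefore
$\|f(Z_n)-f(Z_0)\|_{L_q}\le(C'n^{1/q}+1)\,\|f(Z_1)-f(Z_0)\|_{L_q}$.
\end{proof}

\section{The exponent of smoothness, proof of Theorem \ref{T:main}(c)}

\begin{proof}
Fix $K=2^\kappa$. Let $a_j$ be the least constant such that
\[
\E\|M_n\|^2\le a_j\sum_{s=1}^n\E\|d_s\|^2
\]
for all square integrable $X_r$-valued martingales of length $n=K^j$. It
is finite by the triangle inequality, and $a_0=1$. To estimate $a_j$ we
may assume, by approximation, that $M_n$ is a simple function with values
in $c_{00}$. Then Section \ref{S:decomp} applies with $\zeta=n$.

Let $j\ge1$. Divide $[0,n]$ into consecutive intervals $I_1,\dots,I_K$ of
length $K^{j-1}$, and let $\Delta_l$ be the increment of $M$ over $I_l$.
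Fix $k$ and $o\in L_{k+\kappa}$, and put
\[
W^2=2K\sum_{l=1}^K\sum_vY_v(I_l)^2 .
\]
As in \eqref{E:Doob}, $\E W^2\le32K\sum_l\sum_v\E[\Delta_l]_v^2$.

For $\Lambda>0$ we apply Lemma \ref{L:decomp} with $\mu=\Lambda/(6K)$ and
$\delta=1/(48K^2)$. We let $\sigma_c$ be the first $s\le n$ such that
$Y_v([0,s])>\mu$ for some $v\succeq c$. Then
$\sum_c\PP(\sigma_c\le n)\le KN(\mu)$. At most $2K$ of the intersections
$[t_i,t_{i+1}]\cap I_l$ have positive length. By the triangle and
Cauchy--Schwarz inequalities, $\sum_iA_i\le W$. Hence
\[
\PP([M_n]_{k+\kappa,o}>\Lambda)
\le\PP(Q>\delta\mu)+\delta^2KN(\mu)+\PP(W>\Lambda/2).
\]
We multiply by $2\Lambda$, integrate, use \eqref{E:Doob} and \eqref{E:Q},
and sum over $o$. Since $16\cdot36\,\delta^2K^3\le1/2$, this gives
\[
\E|M_n|_{k+\kappa}^2\le C_K\sum_{s=1}^n\E|d_s|_k^2+\tfrac12\E|M_n|_k^2
+128K\sum_{l=1}^K\E|\Delta_l|_k^2 ,
\]
where $C_K$ depends only on $K$. Substitute this into \eqref{E:scales} and
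estimate each $\E\|\Delta_l\|^2$ by the definition of $a_{j-1}$. We obtain
\[
a_j\le4K+2C_K+256K^{1-\alpha}a_{j-1}.
\]

Let $\beta\in(1-\alpha,1)$, and choose $K$ so that
$256K^{1-\alpha}\le K^\beta$. Then $a_j=O(K^{j\beta})$. Adding zero
differences to reach a length which is a power of $K$, we find a constant
$C$ such that for all martingales and all $n$
\[
\E\|M_n\|^2\le Cn^{\beta}\sum_{s=1}^n\E\|d_s\|^2
\le Cn^{1+\beta}\max_{s\le n}\|d_s\|^2_{L_\infty(X_r)} .
\]
By Theorem \ref{T:Pisier}(2), $X_r$ is $p$-smoothable for
$1<p<2/(1+\beta)$. As $\beta$ decreases to $1-\alpha$, this bound tends to
$2/(2-\alpha)=r$.
\end{proof}

\begin{small}
\begin{thebibliography}{HNVW16}

\bibitem[Bal92]{Bal92} K.~Ball, Markov chains, Riesz transforms and
Lipschitz maps, {\it Geom. Funct. Anal.} {\bf 2} (1992), 137--172.

\bibitem[BR80]{BR80} J.~Bourgain, H.\,P.~Rosenthal, Martingales valued in
certain subspaces of $L^1$, {\it Israel J. Math.} {\bf 37} (1980), 54--75.

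\bibitem[Bur73]{Bur73} D.\,L.~Burkholder, Distribution function
inequalities for martingales, {\it Ann. Probab.} {\bf 1} (1973), 19--42.

\bibitem[EN26]{EN26} A.~Eskenazis, A.~Naor, Metric smoothness, preprint,
2026 (cited in arXiv:2612.16899).

\bibitem[HNVW16]{HNVW16} T.~Hyt\"onen, J.~van Neerven, M.~Veraar, L.~Weis,
{\it Analysis in Banach Spaces, Vol.~I}, Springer, 2016.

\bibitem[Jam74]{Jam74} R.\,C.~James, A separable somewhat reflexive Banach
space with nonseparable dual, {\it Bull. Amer. Math. Soc.} {\bf 80} (1974),
738--743.

\bibitem[LNP09]{LNP09} J.\,R.~Lee, A.~Naor, Y.~Peres, Trees and Markov
convexity, {\it Geom. Funct. Anal.} {\bf 18} (2009), 1609--1659.

\bibitem[LZ88]{LZ88} T.\,J.~Lyons, W.\,A.~Zheng, A crossing estimate for
the canonical process on a Dirichlet space and a tightness result,
{\it Ast\'erisque} {\bf 157--158} (1988), 249--271.

\bibitem[MN13]{MN13} M.~Mendel, A.~Naor, Markov convexity and local
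rigidity of distorted metrics, {\it J. Eur. Math. Soc.} {\bf 15} (2013),
287--337.

\bibitem[Nao12]{Nao12} A.~Naor, An introduction to the Ribe program,
{\it Jpn. J. Math.} {\bf 7} (2012), 167--233.

\bibitem[NPSS06]{NPSS06} A.~Naor, Y.~Peres, O.~Schramm, S.~Sheffield,
Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces,
{\it Duke Math. J.} {\bf 134} (2006), 165--197.

\bibitem[OAI26]{OAI26} OpenAI, Nontrivial Markov type forces
superreflexivity, preprint, September 2026, {\tt github.com/openai/math}.

\bibitem[Ost13]{Ost13} M.\,I.~Ostrovskii, On metric characterizations of
the Radon-Nikod\'ym and related properties of Banach spaces, arXiv preprint,
February 2013.

\bibitem[Per96]{Per96} Y.~Peres, Points of increase for random walks,
{\it Israel J. Math.} {\bf 95} (1996), 341--347.

\bibitem[Pis75a]{Pis75a} G.~Pisier, Martingales with values in uniformly
convex spaces, {\it Israel J. Math.} {\bf 20} (1975), 326--350.

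\bibitem[Pis75b]{Pis75b} G.~Pisier, Un exemple concernant la
super-r\'eflexivit\'e, {\it S\'eminaire Maurey--Schwartz 1974--1975},
\'Ecole Polytechnique, Paris, 1975.

\bibitem[PX87]{PX87} G.~Pisier, Q.~Xu, Random series in the real
interpolation spaces between the spaces $v_p$, in: {\it Geometrical Aspects
of Functional Analysis}, Lecture Notes in Math. {\bf 1267}, Springer, 1987,
185--209.

\end{thebibliography}
\end{small}

\end{document}
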